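# Perfect Kähler packings in arbitrary Kähler classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Witt Nyström proved that the Okounkov domain of an ample line bundle, with its Euclidean metric, fits perfectly into the polarized manifold. We extend this to all Kähler classes. We then prove that every Kähler class on every compact Kähler manifold is perfectly packed by copies of any sufficiently small Euclidean ellipsoid whose volume divides the total volume. This proves the qualitative Nagata–Biran–Szemberg conjecture for all Kähler classes, and symplectic packing stability for all compact Kähler manifolds.

## 1. Introduction

Let $X$ be a connected compact Kähler manifold of dimension $n$, let $\alpha=[\omega]$ be a Kähler class, and put $V=\int_X\alpha^n$. Let $NS_{\mathbb R}$ be the real span of the rational $(1,1)$-classes. Write
$$dd^c=\tfrac{i}{2\pi}\partial\bar\partial,\qquad \omega_0=dd^c|z|^2,\qquad \mu(z)=(|z_1|^2,\dots,|z_n|^2).$$
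For $a\in\mathbb R^n_{>0}$, the ellipsoid $E(a)=\{\sum|z_i|^2/a_i<1\}$ has volume $\int_{E(a)}\omega_0^n=v(a):=a_1\cdots a_n$.

Following [WN], a finite disjoint union $Y$ of domains in $\mathbb C^n$ *fits into* $(X,\alpha)$ if every open $U\Subset Y$ has a holomorphic embedding $f:U\to X$ such that $f_*\omega_0$ extends to a Kähler form in $\alpha$. It *fits perfectly* if also $\int_Y\omega_0^n=V$.

### Previous results

* Witt Nyström [WN] proved that the Okounkov domain $D(L)$ fits perfectly when $\alpha=c_1(L)$, and that $E(1,\dots,1,(L^n))$ does when $L$ is very ample. Trusiani [Tr] gave a multipoint version.
* Darvas, Reboulet, Witt Nyström, Xia and Zhang [DRWXZ] proved the volume formula for Deng's transcendental Okounkov bodies [De], and related these bodies to toric degenerations.
* In 2026, OpenAI [O] proved Nagata's conjecture. They also proved that the Seshadri constant of an ample *line bundle* at $r$ very general points is maximal for $r\ge r_0(X,L)$, in every dimension; see [Te, N1, N2]. By [Ec, Fl], this amounts to a perfect fit of $r$ equal balls.
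* Full *symplectic* packings by $r$ equal balls, for all large $r$, are known for rational classes [Bi, BH], in real dimension four [BHO], and for special Kähler manifolds such as tori and hyperkähler manifolds [LMS, EV].

### New results

Suppose $X=X_0\supset\dots\supset X_n=\{p\}$ is a flag of connected submanifolds, with $X_i=\{z_1=\dots=z_i=0\}$ near $p$. A closed positive current $T\in\alpha$ with analytic singularities has a potential $c\log\sum_l|g_l|^2+O(1)$ near $p$. Its *valuation vector* is $c$ times the lexicographically least exponent occurring in the $g_l$. The Okounkov body $\Delta(\alpha)$ is the closure of the set of valuation vectors.

For $P\subset\mathbb R^n_{\ge0}$, let $P^{ess}$ be its interior relative to $\mathbb R^n_{\ge0}$. Put
$$D(\alpha)=\bigcup_F\mu^{-1}\big((\operatorname{conv}F)^{ess}\big),$$
where $F$ runs over finite sets of valuation vectors. Then $D(c_1(L))\supset D(L)$, so part (a) below contains the main theorem of [WN].

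**Theorem 1.** *Let $\alpha$ be any Kähler class.*

*(a) For every flag, $D(\alpha)$ fits perfectly into $(X,\alpha)$, by embeddings with $f^{-1}(X_i)=\{z_1=\dots=z_i=0\}\cap U$.*

*(b) Even if $X$ has no flag, some bounded convex torus-invariant domain fits perfectly.*

The main result says that the shape can be prescribed.

**Theorem 2.** *For every $(X,\alpha)$ there is $\varepsilon>0$ with the following properties.*

*(a) If $a\in(0,\varepsilon]^n$ and $r\,v(a)=V$, then the disjoint union of $r$ copies of $E(a)$ fits perfectly.*

*(b) If $\alpha\notin NS_{\mathbb R}$ and $a^1,\dots,a^r\in(0,\varepsilon]^n$ satisfy $\sum v(a^j)\le V$, then $\bigsqcup E(a^j)$ fits.*

**Corollary 3.** *Let $(X,\omega)$ be any compact Kähler manifold with $n\ge2$. For all sufficiently large $r$:*

*(a) On the blow-up $\pi$ of $r$ very general points, the class $\pi^*\alpha-(V/r)^{1/n}\sum E_j$ is nef. That is, the multipoint Seshadri constant of $\alpha$ is maximal.*

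*(b) An arbitrarily large fraction of the volume of $(X,\omega)$ can be filled by $r$ disjoint equal symplectic balls.*

To my knowledge these statements are new for classes not proportional to a rational class, apart from the cases listed above. They do not follow formally from the polarized case. The threshold $r_0(X,L)$ depends on $L$, and a class outside $NS_{\mathbb R}$ is not even a limit of rational $(1,1)$-classes. I do not prove that a *single* ellipsoid fits perfectly in every class.

### Method and credits

For $\alpha\in NS_{\mathbb R}$, we decompose $X$ into finitely many toric pieces with adjustable volumes and pack each piece. The decomposition is inspired by Opshtein's singular polarizations [Op] and the pseudo-balls of [BHO]. To pack the pieces we use a two-piece version of the degenerating cubic of [O], as explained in [Te].

For $\alpha\notin NS_{\mathbb R}$, Hodge theory shows that proper subvarieties impose strictly weaker constraints than the volume. Here we use tori without subvarieties, as in [LMS, EV], but as microscopic models inside $X$. Lemma 6.2 adapts a specialization idea from Lehmann's work on mobility [Le]. The rescaling and maximum constructions come from [WN].

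Standard facts on currents and Lelong numbers are in [D].

## 2. Toric models

Let $\mathbb T=(\mathbb C^*)^n$, $x_i=\log|z_i|^2$ and $U_R=\{|x|_\infty<R\}$. A *body* is a compact convex set $P\subset\mathbb R^n$ with nonempty interior. Put
$$H_P(z)=\max_{m\in P}m\cdot x,\qquad \Sigma(a)=\operatorname{conv}(0,a_1e_1,\dots,a_ne_n),\qquad \psi_a=\max_ia_i\log|z_i|^2 .$$

Call $P\subset\mathbb R_{\geq 0}^n$ *down-closed* if $m\in P$ and $0\le m'\le m$ imply $m'\in P$. Then $H_P=\max_{m\in P}\sum m_i\log^+|z_i|^2$ is continuous on $\mathbb C^n$, and translations of $\mathbb C^n$ change it by a bounded function.

A *target* $\mathcal M$ is a complex $n$-manifold $M$ with a set $\mathcal T$ of closed positive $(1,1)$-currents. We require that $T+dd^cg\in\mathcal T$ whenever $T\in\mathcal T$, $g$ has compact support, and $T+dd^cg\ge0$. There are two main examples:

* $(X,\alpha)$, with all closed positive currents in $\alpha$;
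* a body $P$, meaning $\mathbb T$ with all currents $dd^c\phi$ where $\phi$ is psh and $\phi\le H_P+O(1)$.

**Definition.** Write $\mathcal M\succeq(P_1,\dots,P_N)$ if for every $\epsilon>0$ there are $T\in\mathcal T$, radii $R_j\ge1/\epsilon$, and holomorphic embeddings $f_j:U_{R_j}\to M$ with disjoint images, such that
$$f_j^*T=dd^cu_j,\qquad |u_j-H_{P_j}|\le\epsilon R_j .$$

In particular, a fixed error bound on arbitrarily large $U_R$ suffices. The relation is closed under Hausdorff limits of the $P_j$. Relations between bodies are invariant under simultaneous dilation. Also $P\succeq Q$ if $Q\subset P$, or if $Q$ is the image of $P$ under $GL_n(\mathbb Z)\ltimes\mathbb R^n$.

**Lemma 2.1.** *Suppose $\mathcal M\succeq(P_j)_j$. Let $\phi_j\le H_{P_j}+O(1)$ be locally bounded psh functions on $\mathbb T$, let $U\Subset\mathbb T$, and let $0<\theta<1$. Then there are $T\in\mathcal T$ and disjoint embeddings $f_j:U\to M$ with $f_j^*T=\theta\,dd^c\phi_j$.*

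*Consequently, if $P_j\succeq(Q_{jl})_l$ for each $j$, then $\mathcal M\succeq(Q_{jl})_{j,l}$.*

*Proof.* Choose $m_j$ interior to $P_j$ and put $\phi_j'=\theta\phi_j+(1-\theta)m_j\cdot x$. There are $c,C>0$ such that
$$\phi_j'\le H_{P_j}-c|x|_\infty+C\ \text{ on }\mathbb T,\qquad \phi_j'\ge H_{P_j}-C\ \text{ on }U.$$
Take the data of the definition with $\epsilon$ small. Then $\phi_j'+C+\epsilon R_j$ is at least $u_j$ on $U$, and less than $u_j$ where $|x|_\infty\ge R_j/2$. Replace $u_j$ by the maximum of these two functions.

For the second claim, take functions $\phi_j$ and charts witnessing $P_j\succeq(Q_{jl})_l$. Halve the radii, so that the images are relatively compact and $\phi_j$ is bounded on them. Apply the first claim to $\max(\phi_j,H_{P_j}-C')$, with $C'$ large and $\theta$ near $1$. ∎

To *shake* a body along $e_i$ is to translate each chord parallel to $e_i$ so that its lower endpoint lies on $\{m_i=0\}$. This classical operation of Blaschke preserves convexity and volume.

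**Lemma 2.2.** *If a hyperplane cuts $P$ into bodies $P_\pm$, then $P\succeq(P_+,P_-)$. If $P'$ is obtained by shaking $P$, then $P\succeq P'$.*

*Proof.* Let the hyperplane be $m\cdot w=c$, and take
$$\phi=\max_{m\in P}\big(m\cdot x-t|m\cdot w-c|\big).$$
As $t\to\infty$, the function $\phi(x\pm tw)\mp tc$ decreases to $H_{P_\pm}$. The convergence is locally uniform by Dini's theorem.

For shaking, write $P=\{(s,y):g(y)\le s\le g(y)+\ell(y)\}$ and take
$$\phi=\sup_y\Big(g(y)x_1+\ell(y)\log^+\big|(z_1-1)/\tau\big|^2+y\cdot(x_2,\dots,x_n)\Big).$$
This is continuous, psh, and at most $H_P+O(1)$. In the coordinate $(z_1-1)/\tau$, it converges locally uniformly to $H_{P'}$ as $\tau\to0$. ∎

A current has a *pole of type $a$* at $p$ if it has a local potential $u=\psi_a+O(1)$ in some coordinates centred at $p$. The type can be lowered to any $a'\le a$ by locally replacing $u$ with $\max(u,\psi_{a'}-C)$.

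**Lemma 2.3.** *We have $\mathcal M\succeq(\Sigma(a^j))_j$ if and only if, for each $\theta<1$, some $T\in\mathcal T$ has poles of types $\theta a^j$ at distinct points. The points can be chosen outside any given nowhere dense analytic subset.*

*Proof.* Given a pole of type $b$, locally replace $u$ by $\max(u,-R)$ and substitute $z_i=e^{-R/(2b_i)}\zeta_i$. The result is $H_{\Sigma(b)}(\zeta)-R+O(1)$, uniformly in $R$. Let $R\to\infty$ and then $\theta\to1$.

Conversely, apply Lemma 2.1 to $\max(0,\psi_{a^j}(z-\zeta))$ with $\zeta$ near $(2,\dots,2)$. Then remove the truncation at $0$, which is a compactly supported change. The constants in Lemma 2.1 are uniform in $\zeta$, so we may choose $\zeta$ after the embeddings and avoid the given subset. ∎

For $0\in P\subset\mathbb R^d$ and $c\in\mathbb R_{>0}^{n-d}$, put $P*c=\operatorname{conv}(P\times0,\,0\times\Sigma(c))$. Lemma 2.3, applied to $\max(\phi(z),\psi_{\theta c}(w-(1,\dots,1)))$, gives
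$$P\succeq(\Sigma(a^j))_j\ \Longrightarrow\ P*c\succeq(\Sigma(a^j,c))_j. \tag{1}$$

## 3. Kähler forms and the proof of Theorem 1

For a polytope $P\subset\mathbb R^n_{\ge0}$, extend $H_P$ to $\mathbb C^n$ as a maximum over the vertices, with $0\log0=0$. It is continuous on the open set $Y_P=\{H_P>-\infty\}$.

**Lemma 3.1.** *Suppose there is $C$ such that every $U\Subset Y_P$ admits an embedding $f:U\to X$ and a closed positive $T\in\alpha$ with $f^*T=dd^cu$ and $|u-H_P|\le C$. Then $\mu^{-1}(P^{ess})$ fits, by restrictions of these embeddings. The same holds for finite disjoint unions.*

*Proof.* Let $K\subset\mu^{-1}(P^{ess})$ be compact, and let $P'\subset P^{ess}$ be a compact relative neighbourhood of $\mu(K)$. On $\mathbb T$ set
$$\phi=\max_{m\in P'}\sum_i(m_ix_i-m_i\log m_i+m_i).$$
Then $\phi\le|z|^2$, with equality where $\mu(z)\in P'$. So $\phi$ extends to a psh function on $\mathbb C^n$ equal to $|z|^2$ near $K$.

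For some $\delta>0$ we have $(P'+[-\delta,\delta]^n)\cap\mathbb R^n_{\ge0}\subset P$. If $m$ attains the maximum at $z$, it follows that
$$H_P(z)-\phi(z)\ge\delta\sum x_i^++\sum\min(\delta,m_i)\,x_i^--O(1).$$
Suppose the left side is bounded above along a sequence. Then $z$ stays bounded, and each limit $(z,m)$ has $m_i=0$ whenever $z_i=0$. Some vertex of $P$ also has these coordinates zero, so $z\in Y_P$. Thus the sublevel sets of $H_P-\phi$ are relatively compact in $Y_P$.

We can therefore choose $C'$, and then $U$, so that $\phi+C'\ge u+1$ near $K$ and $\phi+C'\le u-1$ outside a compact subset of $U$. Since $T-\omega$ is $dd^c$-exact, $f^*\omega=dd^c\rho$ for a smooth $\rho$. After shrinking $U$ slightly, $\rho$ is bounded. For small $s>0$, the potential
$$\max\big((1-s)(\phi+C')+s|z|^2,\ (1-s)u+s\rho\big)$$
glues with $(1-s)T+s\omega$. The result is a Kähler current $\omega+dd^c\varphi$ equal to $f_*\omega_0$ on a neighbourhood $W$ of $f(K)$.

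By [BK] there are smooth strictly $\omega$-psh functions $\varphi_j\downarrow\varphi$. The convergence is locally uniform on $W$. Take a cutoff $\chi\in C_c^\infty(W)$ equal to $1$ near $f(K)$. For small $s'>0$ and large $j$, take the regularized maximum of $\varphi_j$ and $\varphi+s'(2\chi-1)$ near $\operatorname{supp}\chi$, and extend it by $\varphi_j$. This gives the required Kähler form. The argument applies to several components simultaneously. ∎

**Corollary 3.2.** *If $(X,\alpha)\succeq(P_j)_j$ and the $P_j$ are down-closed, then $\bigsqcup\mu^{-1}(P_j^{ess})$ fits.*

*Proof.* Let $P_j'\subset P_j$ be down-closed polytopes. Apply Lemma 2.1 to $H_{P_j'}(z-\zeta)$, where $\zeta$ translates a given bounded set into a compact subset of $\mathbb T$. This gives the hypothesis of Lemma 3.1 for the $\theta P_j'$. The sets $(\theta P_j')^{ess}$ exhaust $P_j^{ess}$. ∎

**Proof of Theorem 1.** We use the main theorem of [DRWXZ]: for a big class $\beta$ and a flag on a compact Kähler manifold, the convex body $\Delta(\beta)$ has volume $\operatorname{vol}(\beta)/n!$.

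(a) Let $F$ be a finite set of valuation vectors, and let $P=\operatorname{conv}F$. Let $m\in F$ come from $\omega+dd^c\varphi_m$, with coefficient $c_m$. Choose $\gamma\in\mathbb N_{>0}^n$ with $\gamma_1\gg\dots\gg\gamma_n$. Then every exponent lexicographically larger than $m/c_m$ has larger $\gamma$-weight.

Consider the $\omega$-psh function $\max_m(\varphi_m-\gamma\cdot m\log\tau^2)$. Pull its local potential back by $z\mapsto(\tau^{\gamma_i}z_i)_i$. The result differs by a fixed bounded amount from
$$\max_m c_m\log\big(|z^{m/c_m}|^2+o(1)\big),$$
where $o(1)$ is locally uniform on $\mathbb C^n$ as $\tau\to0$. So Lemma 3.1 applies to $P$, with embeddings that respect the flag.

Every compact subset of $D(\alpha)$ lies in one of the sets $\mu^{-1}(P^{ess})$. Finally, $\Delta(\alpha)^\circ\subset\mu(D(\alpha))\subset\Delta(\alpha)$, so the volume is $V$.

(b) Let $\pi$ be the blow-up of a point, and take a flag starting with the exceptional divisor. Apply the same rescaling to $\pi^*\alpha$. The currents descend to $X$, and the charts restricted to $\mathbb T$ avoid the exceptional divisor. Hence $(X,\alpha)\succeq\Delta(\pi^*\alpha)$.

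Shaking successively along $e_1,\dots,e_n$ gives a down-closed body $P$ of volume $V/n!$. The domain $\mu^{-1}(P^{ess})$ is convex, and it fits by Corollary 3.2. ∎

## 4. A degenerating cubic

We write $(s,y)$ for coordinates on $\mathbb R^2$.

**Lemma 4.1.** *Let $\ell$ be concave and piecewise linear on $[0,h]$, with $\ell(h)=0$ and all slopes at most $-6$. Write $\ell=\ell_1+\ell_2$, where $\ell_1=\kappa(h-y)$, $\kappa>0$ and $\ell_2\ge0$. For $u\in[0,1]$ put*
$$P=\{0\le y\le2h,\ 0\le s\le\tfrac12\ell(y/2)\},$$
$$P_1=\{(u-1)\ell_1(y)\le s\le u\ell_1(y)\},\qquad P_2=\{u\ell_1(y)\le s\le u\ell_1(y)+\ell_2(y)\},$$
*with $0\le y\le h$ in $P_1$ and $P_2$. Then $P\succeq(P_1,P_2)$, where $P_2$ is omitted if $\ell_2=0$.*

*Proof.* By closedness, assume that $u_1:=1-u$ is a rational number in $(0,1)$. Choose a small rational $u_2\in(0,u_1/3)$. Let $q=e^{-t/2}$ with $t$ large, and put $c_j=q^{u_j}$. The Weierstrass map $\iota$ identifies $(\mathbb C^*/q^{\mathbb Z})\setminus\{1\}$ with a smooth affine cubic
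$$F(z,w)=w^2-4z^3+g_2z+g_3=0.$$

*Green functions.* The product $\vartheta(\zeta)=\prod_{m\ge0}(1-q^m\zeta)(1-q^{m+1}/\zeta)$ satisfies $\vartheta(q\zeta)=-\vartheta(\zeta)/\zeta$. Hence
$$G_j^\pm(\zeta)=\log\Big|\frac{\vartheta(\pm\zeta/c_j)}{\vartheta(\zeta)}\Big|^2-u_j\log|\zeta/c_j|^2$$
is invariant under $\zeta\mapsto q\zeta$, and $dd^cG_j^\pm=\delta_{\pm c_j}-\delta_1$. For fixed $\delta>0$, the product formula gives
$$\max_\pm G_j^\pm=\log^+|\zeta/c_j|^2-u_j\log|\zeta/c_j|^2+O(1)\quad\text{on }q^{1-\delta}\le|\zeta|\le q^\delta, \tag{2}$$
uniformly as $t\to\infty$.

The points $\pm c_j$ are torsion. So for sufficiently divisible $k$ we have $G_j^\pm=\frac1k\log|g_j^\pm|^2$, where $g_j^\pm$ is an elliptic function whose only pole is at $1$ and has order $k$. Such a function is the restriction of a polynomial $A(z)+wB(z)$ with $\deg A,\deg B\le k/2$. Therefore $\max_\pm G_j^\pm$ extends to a psh function $M_j$ on $\mathbb C^2$, continuous near the cubic, with
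$$M_j\le\tfrac12\log^+|z|^2+\tfrac1k\log^+|w|^2+O(1).$$

*The potential.* Let $Y$ consist of $0$, $h$ and the break points of $\ell$. Put
$$\phi=\max_{y\in Y}\big(\ell_1(y)M_1+\ell_2(y)M_2+y\log|F/\tau|^2\big).$$
Both $(\ell(y)/2,2y)$ and $(\ell(y)/2+3y,0)$ belong to $P$, the second by the slope assumption. Hence
$$\phi\le\big(1+\tfrac{\ell(0)}{2hk}\big)H_P+O(1).$$

*The charts.* Put $R_1=\frac t2\min(u_1,1-u_1)$ and $R_2=tu_2/2$. The annuli $\big|\log|\zeta/c_j|^2\big|\le R_j$ are disjoint and lie in a region where (2) holds. Choose a polynomial vector field $\xi$ with $dF(\xi)=1$ on the cubic. Put
$$\gamma=u\log|c_2/c_1|^2,\qquad \tau_1=\tau,\qquad \tau_2=\tau e^{\kappa\gamma/2}.$$
For small $\tau$, the maps
$$f_j(\zeta_1,\zeta_2)=\iota(c_j\zeta_1)+\tau_j\zeta_2\,\xi(\iota(c_j\zeta_1))$$
are disjoint embeddings of $U_{R_j}$. As $\tau\to0$, we have $F\circ f_j/\tau_j\to\zeta_2$ uniformly.

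Write $x_i=\log|\zeta_i|^2$. For small $\tau$, (2) gives the following, up to errors bounded independently of $t$:

* in the first chart, $M_1=x_1^+-u_1x_1$ and $|M_2|\le u_2t$;
* in the second chart, $M_1=ux_1+\gamma$ and $M_2=x_1^+-u_2x_1$.

In the second chart, $\ell_1(y)\gamma+y\log(\tau_2/\tau)^2=\kappa h\gamma$ does not depend on $y$. So, after subtracting constants,
$$|\phi\circ f_j-H_{P_j}|\le Cu_2R_j+O(1),$$
where $C$ depends only on $\ell$ and $u$.

Dividing $\phi$ by $1+\ell(0)/(2hk)$ adds an error $O(R_j/k)$. Since $P$ is down-closed, we may translate $\mathbb C^2$ so that the images of the charts lie in $\mathbb T$. Now choose, in this order, $u_2$ small, $k$ large, $t$ large and $\tau$ small. ∎

Write $N\times P$ for a list of $N$ copies of $P$.

**Lemma 4.2.** *If $\max a\le\frac14\min b$ and $v(b)=Nv(a)$ with $N\in\mathbb N$, then $\Sigma(b)\succeq N\times\Sigma(a)$.*

*Proof.* Let $\triangle(A,h,W)=\operatorname{conv}((0,0),(A,0),(W,h))$. If $W\ge A$, a vertical shake followed by a horizontal shake gives
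$$\triangle(A,h,W)\succeq\Sigma(W,Ah/W). \tag{3}$$

Suppose $A\ge\frac32B$. Lemma 4.1 with $\ell_2=0$ gives $\Sigma(A,B)\succeq\triangle(2A,B/2,W)$ for all $W\in[0,2A]$. Integer shears extend this to all real $W$. By (3), $\Sigma(A,B)\succeq\Sigma(AB/d,d)$ for every $d\le B/2$.

If $B\le A<\frac32B$, first shear $\Sigma(A,B)$ to $\triangle(A,B,2B)$. Then (3) gives $\Sigma(2B,A/2)$, to which the previous case applies. Thus in all cases
$$\Sigma(A,B)\succeq\Sigma(AB/d,d)\qquad\text{for }0<d\le\tfrac14\min(A,B).$$

Using (1), apply this to the coordinate pairs $(1,n),\dots,(n-1,n)$ in turn, as in [BH]. The last entry increases at each step, and we reach $\Sigma(a_1,\dots,a_{n-1},Na_n)$. Cut this simplex by the hyperplanes through $a_1e_1,\dots,a_{n-1}e_{n-1}$ and $ja_ne_n$, for $0<j<N$. Shake each piece along $e_n$. ∎

**Lemma 4.3.** *Let $Q=\operatorname{conv}(0,(b_1,0),(0,b_2),(s_1,s_2))$ with $0<b_i<s_i$. Put $B=b_1+(s_1-b_1)b_2/s_2$, and assume $s_2-b_2\ge\frac32B$. Let $c\in\mathbb R_{>0}^{n-2}$. If*
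$$\max a\le\tfrac18\min(b_1,c_1,\dots,c_{n-2}),\qquad n!\operatorname{vol}(Q*c)=Nv(a),\quad N\in\mathbb N,$$
*then $Q*c\succeq N\times\Sigma(a)$.*

*Proof.* A horizontal shake turns $Q$ into $\operatorname{conv}(0,(b_1,0),(B,b_2),(0,s_2))$. Shake vertically and interchange the coordinates. The result is a body $P$ as in Lemma 4.1, with $h=B/2$ and with $\ell$ having exactly one break point.

Fix any $\kappa\in[1,2]$, and choose $u\in[0,1]$ such that $u\kappa+\ell_2(0)/h\in\mathbb Z$. The triangle $P_1$ shakes to $\Sigma(\kappa h,h)$.

The quadrilateral $P_2$ has a diagonal from $(u\kappa h+\ell_2(0),0)$ to $(0,h)$. By the choice of $u$, an integer shear makes this diagonal vertical. A vertical shake then gives a triangle of height $h$. A horizontal shake gives $\Sigma(A,h)$, where $A\ge\ell_2(0)\ge4h$. By (1),
$$Q*c\succeq\big(\Sigma(\kappa h,h,c),\ \Sigma(A,h,c)\big),$$
and no volume has been lost.

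Choose $\kappa$ so that $v(\kappa h,h,c)$ is an integer multiple of $v(a)$. Then so is $v(A,h,c)$. Lemma 4.2 applies to both simplices. ∎

## 5. Real ample classes

Fix distinct points $p_j$, coordinates centred at them, and weights $a^j$. For an irreducible subvariety $Z$ of dimension $k\ge1$, let $e_j(Z)$ be the mass of $[Z]\wedge(dd^c\psi_{a^j})^k$ at $p_j$. It is nondecreasing in $a^j$ by Demailly's comparison theorem, and $e_j(X)=v(a^j)$. For a curve,
$$e_j(C)=\sum_{\text{branches at }p_j}\ \min_i\,a_i^j\operatorname{ord}(z_i).$$
If a closed positive current in $\alpha$ has these poles, then $\alpha\cdot C\ge\sum e_j(C)$, by pulling back to the normalization of $C$. We need a converse.

**Lemma 5.1.** *Suppose $\int_Z\alpha^{\dim Z}\ge\sum_je_j(Z)$ for all $Z$, including $X$. Then for each $\theta<1$, some closed positive current in $\alpha$ has poles of types $\theta a^j$ at the $p_j$, in the given coordinates. If $\alpha\in NS_{\mathbb R}$, it suffices to check curves.*

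*Proof.* Decreasing the weights slightly, assume they are rational. Choose $N$ clearing their denominators. Let $\pi$ be a log resolution of the ideal which is $(z_i^{Na^j_i})_i$ at $p_j$ and trivial elsewhere, with $\pi$ an isomorphism away from these points. Let $NE$ be the divisor of the pulled-back ideal. For the strict transform $\tilde Z$ of $Z$,
$$\int_{\tilde Z}(\pi^*\alpha-sE)^k=\int_Z\alpha^k-s^k\sum_je_j(Z). \tag{4}$$

If $\alpha\in NS_{\mathbb R}$, then $X$ is projective. Since $-E$ is $\pi$-nef, the curve inequalities make $\pi^*\alpha-E$ nef. Kleiman's theorem and (4) then give all the other inequalities.

Let $\chi$ be a quasi-psh function, smooth away from the $p_j$ and equal to $\psi_{a^j}+O(1)$ near them. Let $s$ be the supremum of those $\theta\le1$ for which the desired current exists. Small multiples of $\chi$ show that $s>0$. By truncation, the potentials may be taken locally bounded away from the $p_j$. Hence $\beta=\pi^*\alpha-sE$ is a limit of classes of positive currents with bounded potentials, and so is nef.

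Suppose $s<1$. By (4), $\beta$ is big and has positive volume on every subvariety not contained in $E$. The theorem of Collins and Tosatti [CT] says that a nef and big class contains a Kähler current which is smooth outside the union of the subvarieties of volume zero. Add $s[E]$ to such a current and descend to $X$. We obtain a Kähler current in $\alpha$, smooth away from the $p_j$, with potential at most $s\psi_{a^j}+O(1)$ near $p_j$.

Add $\delta\,dd^c\chi$ for small $\delta>0$, and take local maxima with $(s+\delta)\psi_{a^j}-C$. This produces poles of types $(s+\delta)a^j$, a contradiction. ∎

The marked points in the next statement are needed for the induction.

**Proposition 5.2.** *Let $\alpha\in NS_{\mathbb R}$ be Kähler. Fix distinct points $p_1,\dots,p_m$ with coordinates, where $m\ge0$. There is $\delta>0$ such that for every $\delta'>0$ there is $\varepsilon>0$ with the following property.*

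*Let $b^1,\dots,b^m\in[\delta',\delta]^n$ satisfy $\max b^l\le2\min b^l$. Let $a\in(0,\varepsilon]^n$ and $N\in\mathbb N$ satisfy $Nv(a)+\sum v(b^l)=V$. Then for every $\theta<1$, some closed positive current in $\alpha$ has poles of types $\theta b^l$ at the $p_l$, in the given coordinates, and $N$ further poles of type $\theta a$. The further poles can be placed outside any given proper subvariety.*

*Proof.* For $n=1$, use point masses and a smooth form. Let $n\ge2$, and assume the result in dimension $n-1$.

*Step 1: divisors.* By Bertini's theorem, choose smooth connected ample divisors $D_0,\dots,D_M$ with simple normal crossings such that:

* for $1\le l\le m$, the point $p_l$ lies only on $D_l$, which is tangent to $\{z_n=0\}$ there;
* the classes of $D_{m+1},\dots,D_M$ form a basis of $NS_{\mathbb R}$ in which $\alpha$ has positive coordinates.

Since $\max b^l\le2\min b^l$, changing $z_n$ by $O(|z|^2)$ changes $\psi_{b^l}$ by $O(1)$. So we may assume $D_l=\{z_n=0\}$ near $p_l$.

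Fix a small $t_0>0$. For small $\delta$ we can write
$$\alpha=\sum_{i=0}^Mt_i[D_i],\qquad t_l=b_n^l\quad(1\le l\le m).$$
Once $\delta'$ is fixed, all the $t_i$ lie in a fixed compact subset of $(0,\infty)$.

For each $i\ge1$, choose $q_i\in D_0\cap D_i$ on no other component. Choose coordinates there with $D_0=\{z_1=0\}$ and $D_i=\{z_2=0\}$. Give $q_i$ the weight
$$w^i=(\xi_i,\eta_i,c,\dots,c),\qquad \xi_i,\eta_i\in[c,2c].$$

We shall apply the induction hypothesis to each $D_i$. Its marked points are those $p_l$ and $q_j$ that lie on it, with the normal coordinate and its weight deleted. Let $W_i$ be $\int_{D_i}\alpha^{n-1}$ minus the volumes of these marked weights.

First take $\delta$ small. Given $\delta'$, fix $c$ small. We can then ensure that the induction hypothesis applies, that the $W_i$ are bounded away from zero, and that
$$Q_i=\operatorname{conv}\big(0,(\xi_i,0),(0,\eta_i),(t_0,t_i)\big)$$
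satisfies the assumptions on $Q$ in Lemma 4.3.

Next fix an integer $N'$ so large that $d_i=(W_i/N')^{1/(n-1)}$ is always below the inductive threshold for $D_i$. The $d_i$ are bounded away from zero. None of the constants chosen so far depends on $a$, $b^l$, $\xi_i$ or $\eta_i$.

*Step 2: volumes.* Consider the list of bodies
$$Q_i*(c,\dots,c)\quad(i\ge1),\qquad N'\times\Sigma(d_i,\dots,d_i,t_i)\quad(i\ge0). \tag{5}$$
Their individual volumes, multiplied by $n!$, are $c^{n-2}(t_i\xi_i+t_0\eta_i)$ and $t_iW_i/N'$. The total is
$$\sum_it_i\int_{D_i}\alpha^{n-1}-\sum_lv(b^l)=Nv(a).$$

For small $\varepsilon$, we can make every one of these numbers a multiple of $v(a)$:

1. For $i\ge1$, choose $\xi_i\in[c,2c]$ with $t_iW_i\in N'v(a)\mathbb Z$.
2. Choose $\eta_i\in[c,\frac32c]$ with $c^{n-2}(t_i\xi_i+t_0\eta_i)\in v(a)\mathbb Z$. The formula for the total then gives $t_0W_0\in v(a)\mathbb Z$.
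3. Increase $\eta_1$ by $jv(a)/(t_0c^{n-2})$, with $0\le j<N'$, so that $t_0W_0\in N'v(a)\mathbb Z$.

By Lemmas 4.2 and 4.3, the bodies (5) then yield $N$ copies of $\Sigma(a)$ in total.

*Step 3: poles on $X$.* Fix $\theta<\theta_1<1$. By induction, $D_i$ carries a closed positive current in $\alpha|_{D_i}$ with its marked poles scaled by $\theta_1$, and with $N'$ new poles of type $\theta_1(d_i,\dots,d_i)$ away from the other components. At each new point, extend the coordinates by an equation $z_n$ of $D_i$, and assign the weight $(d_i,\dots,d_i,t_i)$.

We check the curve inequalities on $X$ for all these points, with all weights multiplied by $\theta_1$. If $C\subset D_i$, the inequality follows from the current on $D_i$. Otherwise $\alpha\cdot C=\sum t_i\,D_i\cdot C$ is a sum of nonnegative local contributions. At each of our points the contribution is at least $e_j(C)$, because the weight of a normal coordinate is at most the coefficient of its divisor.

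Lemma 5.1 now gives an $\omega$-psh function $\varphi$ with all these poles, scaled by $\theta$.

*Step 4: the quadrilaterals.* Write $\sum t_i[D_i]=\omega+dd^c\varphi_D$, and for large $R$ put
$$\varphi_R=\max\big(\varphi,\ \theta(\varphi_D+R)\big).$$
The pole types at the $p_l$ and at the new points are unchanged.

Put $R_i=R/(t_0/\xi_i+t_i/\eta_i-1)>0$. In a small fixed ball about $q_i$, replace $\varphi_R$ by $\max(\varphi_R,-\theta R_i)$. After the substitution $z_j=e^{-R_i/(2w^i_j)}\zeta_j$, the local potential becomes
$$\theta\max\big(0,\ \psi_{w^i}(\zeta),\ t_0\log|\zeta_1|^2+t_i\log|\zeta_2|^2\big)-\theta R_i+O(1),$$
uniformly in $R$. The maximum is $H_{Q_i*(c,\dots,c)}$. Having fixed $R$, truncate and rescale at the new points as in Lemma 2.3, with radii much larger than $R$.

Let $\mathcal M$ be the target $X\setminus\{p_1,\dots,p_m\}$, with the currents in $\alpha$ that have the prescribed poles of types $\theta b^l$. We have shown that $\mathcal M$ dominates the list (5) dilated by $\theta$. By Step 2, $\mathcal M\succeq N\times\Sigma(\theta a)$.

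Lemma 2.3 gives $N$ poles of type $\theta^2a$ outside any given proper subvariety. Lower the marked types to $\theta^2b^l$. Since $\theta<1$ was arbitrary, the induction is complete. ∎

Taking $m=0$ and applying Lemma 2.3 and Corollary 3.2 proves **Theorem 2(a) for $\alpha\in NS_{\mathbb R}$**.

## 6. Classes outside $NS_{\mathbb R}$

Assume now that $\alpha\notin NS_{\mathbb R}$, so $n\ge2$. A real $(k,k)$-form is called *nonnegative* if it is nonnegative on every complex $k$-plane. Positive currents are understood to be strongly positive, so they pair nonnegatively with such forms.

### 6.1. An identity from Hodge theory

**Lemma 6.1.** *There are a smooth real $(1,1)$-form $\chi$ and smooth nonnegative $(k,k)$-forms $\eta_k$, for $1\le k<n$, such that*
$$\int_X\chi\wedge\omega^{n-1}=0,\qquad \int_Z\eta_k=k\int_Z\chi\wedge\omega^{k-1}$$
*for every $k$-dimensional subvariety $Z$. Moreover, there is a point $x_0$ at which no $\eta_k$ vanishes.*

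*Proof.* Let $\mathfrak g$ be the Lie algebra of degree-preserving derivations of $H^*(X,\mathbb R)$ that annihilate the classes of all subvarieties, including points. It is defined over $\mathbb Q$. It contains the derivation $J$ acting by $i(p-q)$ on $H^{p,q}$.

The common kernel of $\mathfrak g$ on $H^2$ is therefore a rational subspace contained in $H^{1,1}$. So it lies in $NS_{\mathbb R}$, and $\xi\alpha\ne0$ for some $\xi\in\mathfrak g$. If $\xi\alpha$ is not of type $(1,1)$, replace $\xi$ by $[J,\xi]$. We may thus assume that the nonzero class $\xi\alpha$ has type $(1,1)$ or type $(2,0)+(0,2)$.

Let $\beta$ and $\rho$ be the harmonic representatives of $\xi\alpha$ and $\xi^2\alpha$. If $\dim Z=k\le n$ and $\gamma\in H^{2k}$, then $\int_Z\xi\gamma=\int_X\xi(\gamma\cup[Z])=0$. Taking $\gamma=\alpha^n$ and $\gamma=\xi(\alpha^k)$ gives
$$\int_X\beta\wedge\omega^{n-1}=0,\qquad \int_Z\big(\rho\wedge\omega^{k-1}+(k-1)\beta^2\wedge\omega^{k-2}\big)=0. \tag{6}$$

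In a coframe with $\omega=i\sum\epsilon_j\wedge\bar\epsilon_j$, write
$$\beta=i\sum_{j,l} B_{jl}\,\epsilon_j\wedge\bar\epsilon_l\qquad\text{or}\qquad\beta=2\operatorname{Re}\sum_{j<l}B_{jl}\,\epsilon_j\wedge\epsilon_l.$$
In the first case $B$ is Hermitian. Its trace is constant by harmonicity, hence zero by (6). In the second case $B$ is antisymmetric.

The squared norm of contraction with $\beta$ defines a real $(1,1)$-form $\sigma$ with diagonal entries $\sigma_{jj}=\sum_l|B_{jl}|^2$. Taking upper signs in the first case and lower signs in the second, put
$$\chi=\sigma\mp\rho^{1,1},\qquad \eta_k=k\,\sigma\wedge\omega^{k-1}\pm k(k-1)(\beta^2)^{2,2}\wedge\omega^{k-2}\qquad(1\le k\le n).$$
By (6), $\int_Z\eta_k=k\int_Z\chi\wedge\omega^{k-1}$.

Restrict to the span $W$ of the first $k$ frame vectors and divide by $\omega^k|_W$. The first term of $\eta_k$ gives $\sum_{j\le k}\sigma_{jj}$. In both cases, the second gives $(\sum_{j\le k}B_{jj})^2-\sum_{j,l\le k}|B_{jl}|^2$. Hence
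$$\frac{\eta_k|_W}{\omega^k|_W}=\Big(\sum_{j\le k}B_{jj}\Big)^2+\sum_{j\le k<l}|B_{jl}|^2 .$$
So $\eta_k$ is nonnegative. Also $\eta_n=0$, which gives $\int_X\chi\wedge\omega^{n-1}=0$.

At a point where $\beta\ne0$, some unitary frame has $B_{1n}\ne0$. In the Hermitian case this holds because $B$ is not scalar. At such a point no $\eta_k$ with $k<n$ vanishes. ∎

A generic flag in $T_{x_0}X$ has $\eta_k$ positive on its $k$-dimensional member, for every $k<n$. Fix coordinates at $x_0$ in which $\omega(x_0)=\omega_0$ and this flag is $(\mathbb C^k\times0)_k$.

### 6.2. Currents on tori

For a torus $A=\mathbb C^n/\Lambda$, put $v(A)=\int_A\omega_0^n$. For a positive current $S$ of bidimension $(k,k)$, put $\|S\|=\int S\wedge\omega_0^k$. When $S$ is closed, let $\nu(S)$ be its Lelong number at $0$.

Call $A$ *generic* if it has no proper subvarieties of positive dimension. Generic tori are dense, since a very general torus has no nonzero Hodge classes in degrees $2,\dots,2n-2$.

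Let $A$ be generic, let $h$ be a constant Kähler form, and let $0<b<(\int_Ah^n)^{1/n}$. By Demailly–Păun [DP], the Kähler cone is a connected component of the set of classes having positive volume on all subvarieties. So $\pi^*[h]-bE$ is Kähler on the blow-up of $0$. Thus there is an $h$-psh function $\psi$, smooth off $0$, with $\psi=b\log|z|^2+O(1)$ near $0$.

The measure $S\wedge(h+dd^c\psi)^k$ has mass at least $b^k\nu(S)$ at $0$. Hence every closed positive $S$ on a generic torus satisfies
$$\int S\wedge h^k\ge\Big(\int_Ah^n\Big)^{k/n}\nu(S). \tag{7}$$

**Lemma 6.2.** *For $1\le k<n$, let $\eta_k$ be a constant nonnegative $(k,k)$-form which is positive on $\mathbb C^k\times0$. For every $M>0$ there is a generic torus $A$ such that, for all $k<n$ and all closed positive $S$ of bidimension $(k,k)$,*
$$\int S\wedge\eta_k=0\quad\Longrightarrow\quad\|S\|\ge M\,v(A)^{k/n}\nu(S).$$

*Proof.* The property is invariant under dilation of the lattice. We use induction on $n$; for $n=1$ there is nothing to prove.

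Let $L\ge1$ be large. Choose $A'$ of dimension $n-1$ satisfying the statement for the restricted forms, with constant $L$ and $v(A')=1$. Let $A''$ be an elliptic curve of area $L$. On $A_0=A'\times A''$, write $\omega_0=\omega'+\omega''$ and $D=A'\times0$. Then $v(A_0)=nL$.

Suppose $\int S\wedge\eta_k=0$ on $A_0$. By the Skoda–El Mir theorem, $S_1=\mathbf 1_DS$ and $S_2=S-S_1$ are closed and positive. By the support theorem, $S_1$ is a current on $D$, and it satisfies $\int S_1\wedge\eta_k=0$. If $k=n-1$, then $S_1$ is a multiple of $[D]$ and so vanishes. Otherwise the induction hypothesis applies. In either case
$$\nu(S_1)\le\|S\|/L .$$

We now bound $\nu(S_2)$. On $A'$ choose a $2\omega'$-psh function $\psi$, smooth off $0$ and equal to $\log|z'|^2-C$ near $0$. To obtain it, use the construction above with $1<b<2$ and take a local regularized maximum. On $A''$ choose $g$ with $dd^cg=\delta_0-\omega''/L$.

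The functions $u_j=\log(e^{\psi-j}+e^g)$ are smooth off the origin of $A_0$ and equal $\log|z|^2+O(1)$ near it. They satisfy
$$dd^cu_j\ge-2\lambda_j\omega'-\omega''/L,\qquad \lambda_j=\frac{e^{\psi-j}}{e^{\psi-j}+e^g}.$$

The current $R=S_2\wedge(2\omega_0+dd^cu_0)^{k-1}$ is closed and positive, with $\nu(R)\ge\nu(S_2)$ and $\|R\|=2^{k-1}\|S_2\|$. It has no mass on $D\setminus\{0\}$, because $u_0$ is smooth there. It has no mass at $0$, because it has bidimension $(1,1)$.

The signed measure $R\wedge dd^cu_j$ has total mass zero and an atom $\nu(R)$ at $0$. Hence
$$\nu(R)\le\int R\wedge(2\lambda_j\omega'+\omega''/L).$$
Since $\lambda_j\to0$ off $D$, dominated convergence gives $\nu(S_2)\le2^{k-1}\|S\|/L$.

Altogether, for large $L$,
$$v(A_0)^{k/n}\nu(S)\le(nL)^{(n-1)/n}\,2^nL^{-1}\|S\|\le\|S\|/(2M).$$

The inequality with constant $M$ then holds for all lattices near that of $A_0$. Otherwise, normalize counterexamples to have mass $1$, lift them to $\mathbb C^n$, and take a weak limit. Lelong numbers are upper semicontinuous under weak convergence, so the limit would violate the last inequality. Choose a generic torus among these nearby ones. ∎

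For a $k$-dimensional analytic set $Z$, put $\nu(Z,p,s)=s^{-2k}\int_{Z\cap B(p,s)}\omega_0^k$. This is nondecreasing in $s$.

**Lemma 6.3.** *Let $\Theta$ be a constant real $(k,k)$-form and let $m>0$. Suppose $\int S\wedge\Theta\ge m\nu(S)$ for all closed positive $S$ on $\mathbb C^n/\Lambda$. Let $Q\subset\mathbb C^n$ be open, and let $\rho\in C_c^\infty(Q,[0,1])$ equal $1$ near a compact set $K$. Then, as $\epsilon\to0$,*
$$m\,\epsilon^{2k}\sum_{p\in K\cap\epsilon\Lambda}\nu(Z,p,\epsilon^2)\le\int_Z\rho\,\Theta+o(1)\int_Z\omega_0^k,$$
*uniformly over $k$-dimensional analytic sets $Z\subset Q$ of finite volume.*

*Proof.* Take any sequences $\epsilon_j\to0$ and $Z_j$, and put $V_j=\int_{Z_j}\omega_0^k$. Let $S_j$ be the push-forward of $\epsilon_j^{2k}V_j^{-1}\rho[Z_j]$ by $z\mapsto z/\epsilon_j\bmod\Lambda$. Then
$$\|S_j\|\le1,\qquad \int S_j\wedge\Theta=V_j^{-1}\int_{Z_j}\rho\,\Theta.$$
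The mass of $dS_j$ is $O(\epsilon_j)$, since a $(2k-1)$-form pulls back with size $O(\epsilon_j^{1-2k})$. So a subsequence converges to a closed positive current $S$.

For fixed small $s$ and large $j$, monotonicity gives
$$s^{-2k}\int_{B(0,s)}S_j\wedge\omega_0^k\ge V_j^{-1}\epsilon_j^{2k}\sum_p\nu(Z_j,p,\epsilon_j^2).$$
Let $j\to\infty$ and then $s\to0$. The upper limit of the right side is at most $\nu(S)$, and $m\nu(S)\le\int S\wedge\Theta$. This rules out any sequence of counterexamples. ∎

### 6.3. Proper subvarieties leave room to spare

**Proposition 6.4.** *There are finitely many disjoint coordinate balls $B(p_i,s_i)$ in $X$ and numbers $b_i>0$ such that $\sum b_i^n>V$, while*
$$\sum_ib_i^k\,\nu(Z,p_i,s_i)\le\int_Z\alpha^k$$
*for every subvariety $Z$ of dimension $0<k<n$.*

*Proof.* For small $t>0$, put $h_t=\omega-t\chi$ and $\Theta_k=h_t^k+t\eta_k$. Lemma 6.1 gives, with $C$ independent of $Z$ and $t$,
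$$\int_Z\Theta_k\le(1+Ct^2)\int_Z\omega^k,\qquad \int_Xh_t^n\ge V-Ct^2. \tag{8}$$

Take $A=\mathbb C^n/\Lambda$ from Lemma 6.2 for the forms $\eta_k(x_0)$, with $M=3$ and $v(A)=1$. In any chart, regard $\Theta_k(x)$ as a constant form on $A$, and put $b(x)=(h_t^n/\omega_0^n)(x)^{1/n}$. By (7),
$$\int S\wedge\Theta_k(x)\ge b(x)^k\nu(S). \tag{9}$$

We claim that there are $c>0$ and a neighbourhood $\Omega$ of $x_0$, both independent of small $t$, such that in the chart fixed at $x_0$,
$$\int S\wedge\Theta_k(x)\ge(1+ct)^kb(x)^k\nu(S)\qquad(x\in\Omega). \tag{10}$$
If $\|S\|\ge2\nu(S)$, this holds because $h_t(x)$ is close to $\omega_0$. The set of $S$ with $\|S\|=1$ and $\nu(S)\ge\frac12$ is weakly compact, and $\int S\wedge\eta_k(x_0)>0$ on it by the choice of $A$. So if $\|S\|\le2\nu(S)$, then for $x$ near $x_0$,
$$\int S\wedge\eta_k(x)\ge c_1\|S\|\ge c_1\nu(S)$$
with a fixed $c_1>0$. Together with (7), this proves (10).

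Now fix $t$. Choose finitely many small disjoint open coordinate cubes $Q_l$, covering almost all the volume of $X$ and of $\Omega$. For cubes inside $\Omega$, use the chart fixed at $x_0$. Choose points $x_l\in Q_l$ and slightly smaller closed cubes $K_l\subset Q_l$. Put $\beta_l=(1+ct)b(x_l)$ for cubes inside $\Omega$, and $\beta_l=b(x_l)$ for the others.

By continuity and (8), we can arrange that $\Theta_k\ge(1-t^2)\Theta_k(x_l)$ on $Q_l$, and that
$$\sum_l\beta_l^n\int_{K_l}\omega_0^n\ge V+c't-C't^2,$$
where $c',C'>0$ are independent of $t$.

Take the balls $B(p,\epsilon^2)$ with $p\in K_l\cap\epsilon\Lambda$. They are disjoint for small $\epsilon$. Apply Lemma 6.3 in each cube, using (9) or (10), and sum. By (8), for small $\epsilon$ and all $Z$,
$$\sum_{l,p}(\epsilon^2\beta_l)^k\,\nu(Z,p,\epsilon^2)\le(1+C''t^2)\int_Z\omega^k,$$
with $C''$ independent of $t$.

Assign to each ball in $Q_l$ the number $\epsilon^2\beta_l/(1+C''t^2)$. The required inequalities follow. Since $\epsilon^{2n}\#(K_l\cap\epsilon\Lambda)\to\int_{K_l}\omega_0^n$, the sum of the $n$-th powers of these numbers tends to a limit of at least $V+c't-O(t^2)$. This exceeds $V$ if $t$ was chosen small. ∎

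### 6.4. Proof of Theorem 2(b)

**Lemma 6.5.** *Let $P_1,\dots,P_m$ be bodies with $n!\sum\operatorname{vol}P_i>V$. There is $\varepsilon>0$ such that every finite family $a^j\in(0,\varepsilon]^n$ with $\sum v(a^j)\le V$ has a partition $I_1,\dots,I_m$ satisfying $P_i\succeq(\Sigma(a^j))_{j\in I_i}$.*

*Proof.* The hyperplanes $m_i/a_i=m_j/a_j$ cut the box $\prod[0,a_i]$ into $n!$ simplices. One is $\operatorname{conv}(0,a_1e_1,a_1e_1+a_2e_2,\dots)$, and shaking it along $e_1,\dots,e_n$ in turn gives $\Sigma(a)$. The others are treated in the same way, in permuted order. Hence $\prod[0,a_i]\succeq n!\times\Sigma(a)$.

Fix $\lambda>1$ and $L>0$. Round every $a_i^j$ up to an integer power of $\lambda$. The sum of all powers of $\lambda$ that can occur is $O(\varepsilon)$. Add fewer than $n!$ simplices of each type, so that each multiplicity is divisible by $n!$. This adds volume $O(\varepsilon^n)$. It now suffices to obtain the corresponding boxes, whose total volume is at most $\lambda^nV/n!+O(\varepsilon^n)$.

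For $i=1,\dots,n$ in turn, group the current boxes by their last $n-i$ side lengths. Within each group, stack them greedily along $e_i$ into larger boxes whose first $i$ sides equal $L$. All but one of the new boxes in each group are filled to a fraction at least $1-\lambda\varepsilon/L$. The exceptional boxes have total volume $O(\varepsilon^{n-i})$ if $i<n$, and at most $L^n$ if $i=n$.

We end with cubes of side $L$ and total volume at most $\lambda^nV/n!+L^n+o(1)$ as $\varepsilon\to0$. For $\lambda$ near $1$, $L$ small, and then $\varepsilon$ small, the $P_i$ contain this many cubes of the grid $L\mathbb Z^n$. The cubes, and the original boxes, are recovered by successive hyperplane cuts. Lemma 2.2 finishes the proof. ∎

Take the balls of Proposition 6.4, and choose $b_i'<b_i$ with $\sum(b_i')^n>V$. Apply Lemma 6.5 to $P_i=\Sigma(b_i',\dots,b_i')$; this determines $\varepsilon$.

Let $(a^j)$ be as in Theorem 2(b), and fix $\theta<1$. By Lemma 2.3 there is a psh function $\phi_i\le b_i'\log^+|z|^2+O(1)$ with poles of types $\theta a^j$ for $j\in I_i$. It extends from $\mathbb T$ to $\mathbb C^n$. Outside small neighbourhoods of the poles, replace it by $\max(\phi_i,b_i\log^+|z|^2-C)$ with $C$ large.

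After a dilation, $\phi_i$ is a psh function on $B(p_i,s_i)$ with the same pole types. It is locally bounded away from the poles, and equals $b_i\log|z-p_i|^2$ plus a constant near the boundary. Let $e_j$ refer to the weights $\theta a^j$ at these poles. For $0<k=\dim Z<n$, Stokes' theorem and Proposition 6.4 give
$$\sum_je_j(Z)\le\sum_i\int_{Z\cap B(p_i,s_i)}(dd^c\phi_i)^k=\sum_ib_i^k\,\nu(Z,p_i,s_i)\le\int_Z\alpha^k .$$
For $Z=X$, we have $\sum e_j(X)=\theta^n\sum v(a^j)\le V$.

Lemma 5.1 gives a current in $\alpha$ with poles of types $\theta^2a^j$. Since $\theta<1$ was arbitrary, Lemma 2.3 gives $(X,\alpha)\succeq(\Sigma(a^j))_j$. By Corollary 3.2 the ellipsoids fit. This proves Theorem 2(b), and with it the remaining case of Theorem 2(a). ∎

## 7. Proof of Corollary 3

Let $r$ be so large that $b=(V/r)^{1/n}\le\varepsilon$.

(a) The proof of Theorem 2 gives, for each $s'<b$, a current in $\alpha$ with $r$ poles of type $(s',\dots,s')$. After truncation, its potential is locally bounded elsewhere. So $\pi^*\alpha-s'\sum E_j$ is nef on the blow-up of these points, and $\pi^*\alpha-s\sum E_j$ is Kähler for $0<s<s'$. The latter class remains Kähler for nearby configurations.

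By [DP, Theorem 0.9], in a family of compact Kähler manifolds over a connected smooth base, the Kähler cones are invariant under parallel transport outside a countable union of proper analytic subsets. Apply this to the family of blow-ups over the configuration space, where our class is flat and of type $(1,1)$. It is therefore Kähler at very general configurations. Let $s$ increase to $b$ along a sequence.

(b) Apply Theorem 2(a) with $a=(b,\dots,b)$. By Moser's theorem, every Kähler form in $\alpha$ is symplectomorphic to $\omega$. ∎

## References

[Bi] P. Biran, *A stability property of symplectic packing*, Invent. Math. 136 (1999).

[BK] Z. Błocki, S. Kołodziej, *On regularization of plurisubharmonic functions on manifolds*, Proc. Amer. Math. Soc. 135 (2007).

[BH] O. Buse, R. Hind, *Ellipsoid embeddings and symplectic packing stability*, Compos. Math. 149 (2013).

[BHO] O. Buse, R. Hind, E. Opshtein, *Packing stability for symplectic four-manifolds*, Trans. Amer. Math. Soc. 368 (2016).

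[CT] T. Collins, V. Tosatti, *Kähler currents and null loci*, Invent. Math. 202 (2015).

[D] J.-P. Demailly, *Complex Analytic and Differential Geometry*, Chapter III.

[De] Y. Deng, *Transcendental Morse inequality and generalized Okounkov bodies*, arXiv:1503.00112.

[DP] J.-P. Demailly, M. Păun, *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. 159 (2004).

[DRWXZ] T. Darvas, R. Reboulet, D. Witt Nyström, M. Xia, K. Zhang, *Transcendental Okounkov bodies*, arXiv:2309.07584.

[Ec] T. Eckl, *Kähler packings and Seshadri constants on projective complex surfaces*, arXiv:1409.3664.

[EV] M. Entov, M. Verbitsky, *Unobstructed symplectic packing for tori and hyper-Kähler manifolds*, J. Topol. Anal. 8 (2016).

[Fl] A. Fleming, *Kähler packings of projective complex manifolds*, arXiv:1905.03140.

[Le] B. Lehmann, *Volume-type functions for numerical cycle classes*, Duke Math. J. 165 (2016).

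[LMS] J. Latschev, D. McDuff, F. Schlenk, *The Gromov width of 4-dimensional tori*, Geom. Topol. 17 (2013).

[N1] *Nagata's conjecture and multipoint Seshadri constants via Newton–Okounkov bodies*, arXiv:2612.12634.

[N2] *Maximal multipoint Seshadri constants and non-polyhedral nef cones*, arXiv:2612.07738.

[O] OpenAI, *Nagata's conjecture for plane curves*; *Maximal Seshadri constants on arbitrary polarized surfaces*; and the companion manuscript on higher dimensions, github.com/openai/math (2026).

[Op] E. Opshtein, *Singular polarizations and ellipsoid packings*, Int. Math. Res. Not. (2013).

[Te] J. Tevelev, *On OpenAI's proof of the Nagata conjecture*, arXiv:2610.30050.

[Tr] A. Trusiani, *Multipoint Okounkov bodies*, arXiv:1804.02306.

[WN] D. Witt Nyström, *Okounkov bodies and the Kähler geometry of projective manifolds*, arXiv:1510.00510.
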